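\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title[Connectedness of the space of vacuum initial data]{A continuous Jang deformation and the connectedness of the space of vacuum initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

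\begin{abstract}
We prove that the space of asymptotically flat solutions of the vacuum constraint equations on $\R^3$ is path-connected. Nothing is assumed about the mean curvature or the size of the data, and trapped surfaces are allowed. The same holds on every once-punctured closed oriented $3$-manifold of positive scalar curvature. The main step is to realize the passage from an initial data set to its conformally deformed Jang graph as a path along which the dominant energy condition holds.
\end{abstract}

\maketitle

\section{Introduction}

The states of an isolated gravitating system are described by asymptotically flat initial data sets $(M,g,k)$, where $g$ is a Riemannian metric and $k$ a symmetric $2$-tensor on a $3$-manifold $M$. Absorbing a factor of $8\pi$, we write their energy and momentum densities as
\begin{equation}\label{constraints}
\mu=\tfrac12\left(R_g+(\Tr_gk)^2-|k|_g^2\right),\qquad J=\Div_gk-d\Tr_gk .
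\end{equation}
The data are vacuum if $\mu=0$ and $J=0$, and they satisfy the strict dominant energy condition if $\mu>|J|_g$. A basic question about the phase space of general relativity, asked by Smith-Weinstein \cite{SW00}, is whether the space of vacuum data is connected. On $\R^3$ it asks whether every gravitational field can be switched off continuously without violating the constraints.

In the maximal case $\Tr_gk=0$ we have $R_g\geq0$, and the conformal method reduces the question to one about scalar curvature. Smith-Weinstein \cite{SW00,SW04} answered it for metrics with a quasiconvex foliation. Marques \cite{Marques} then proved, using Ricci flow with surgery, that the space of all maximal vacuum data on $\R^3$ is path-connected. Hirsch-Lesourd \cite{HL} obtained a version for maximal data with boundary, and Bamler-Kleiner \cite{BamlerKleiner} determined the homotopy type of the space of positive scalar curvature metrics on closed $3$-manifolds.

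Without maximality $R_g$ has no sign and this reduction is lost. One cannot simply evolve to a maximal slice, since such slices are known to exist only under an interior condition on the spacetime \cite{Bartnik84} or a smallness condition on $\Tr_gk$ \cite{ChenWu}. For other work on the topology of spaces of initial data, see Gl\"ockle \cite{Glockle,Glockle2}, Ammann-Gl\"ockle \cite{AG} and, more recently, Gicquaud-Gl\"ockle \cite{GG}. To our knowledge the question of Smith-Weinstein has remained open for general data.

We answer it for the following manifolds. The space $\cV(M)$ of asymptotically flat vacuum data on $M$ carries the usual weighted Sobolev topology, cf.\@ Definition \ref{defX}.

\begin{defn}
A manifold $M$ is admissible if it is the complement of a point in a finite connected sum of spherical space forms and copies of $S^2\times S^1$.
\end{defn}

By the work of Gromov-Lawson, Schoen-Yau and Perelman, these connected sums are exactly the closed oriented $3$-manifolds that carry positive scalar curvature.

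\begin{thm}\label{main}
If $M$ is admissible, then $\cV(M)$ is path-connected.
\end{thm}

Taking the complement of a point in $S^3$, we obtain the following.

\begin{cor}
Every asymptotically flat vacuum initial data set on $\R^3$ can be deformed to the trivial data $(\delta,0)$ through asymptotically flat vacuum initial data sets.
\end{cor}

Our starting point is the strategy of Alaee-Lesourd-Yau \cite{ALY}, which goes back to Schoen-Yau \cite{SY}. To prove a localized Penrose inequality, they replace the data by the Jang graph $\bar g=g+df^2$, modify it in a collar, remove the divergence term in its scalar curvature by a conformal change, and then argue in Riemannian geometry. Deformations of this kind, including those of \cite{BrayKhuri,BDKS,OpenAI}, produce a metric from an initial data set in one step. They use a single component of the energy-momentum vector $(\mu,J)$. A question of connectedness requires a path, and all four components must be controlled along it. The next theorem provides such a path. Its hypotheses are explained in Definitions \ref{defnorm} and \ref{defJang}.

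\begin{thm}\label{thmJang}
Let $(g,k)$ be normalized, and let $\bar g=g+df^2$ be a Jang graph with slowly varying profile $\Theta$. Then there is a path of initial data sets $(g_s,k_s)$, $0\leq s\leq1$, with the following properties:
\begin{itemize}
\item[(i)] each $(g_s,k_s)$ satisfies the strict dominant energy condition,
\item[(ii)] $(g_1,k_1)=(g,k)$,
\item[(iii)] $g_0=u_0\bar g$ and $k_0=\frac12j_0\,u_0^{-1/2}\,\Theta(f)\,g_0$, for a function $u_0>0$ and a universal constant $j_0\geq1$.
\end{itemize}
\end{thm}

The classical Jang equation is the case $\Theta=0$, and then the path ends at time-symmetric data. To construct the path we regard $g$, following Bray-Khuri \cite{BrayKhuri}, as the metric of the graph $t=f$ in $-dt^2+\bar g$. We flatten this graph inside the static spacetimes $-u^{-1}dt^2+u\bar g$, and we scale down the difference between $k$ and the second fundamental form of the graph at the same rate. With this choice of lapse the Hessian of $u$ drops out of the momentum. The remaining uncontrolled terms occur only in the combination which the original momentum constraint controls.

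A second difficulty is that the classical Jang equation blows up at marginally trapped surfaces and says nothing behind them. A nonzero profile $\Theta$ prevents the blow-up. The path then ends at umbilic data, made of expanding and contracting regions joined by long necks. We make the necks round as in Mantoulidis-Schoen \cite{MS}. We then treat each region using the fact, exploited by Gl\"ockle \cite{Glockle}, that any metric satisfies the dominant energy condition if it expands fast enough. Ricci flow is not used. Our paths do not stay maximal, so we do not recover the theorem of Marques.

Finally, the matter introduced along the way has to be removed.

\begin{prop}\label{propwaves}
Let $(g_t,k_t)$, $0\leq t\leq1$, be a path of asymptotically flat data with vacuum endpoints. Assume that it is strict on $(0,1)$ in the sense of Definition \ref{defX}, and that $J=0$ for $t$ near $0$ and $1$. Then its endpoints are joined by a path in $\cV(M)$.
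\end{prop}

The proof trades the matter for high-frequency gravitational waves. This mechanism is due to Choquet-Bruhat \cite{CB} and Burnett \cite{Burnett}, and it has been used to construct exact solutions by Huneau-Luk \cite{HuneauLuk} and Touati \cite{Touati}. We combine it with the correction scheme of Corvino-Schoen \cite{CS}.

We do not study higher homotopy groups, nor manifolds that are not admissible. For the latter, the obstruction of \cite{Glockle2} suggests that $\cV(M)$ is disconnected.

\section{Definitions and Preliminaries}

Throughout, $M$ is the complement of a point in a closed connected oriented $3$-manifold. We fix coordinates $x$ on its end, put $r=|x|$, and extend the Euclidean metric $\delta$ to $M$. We fix $p>3$ and $\frac12<q<q_1<1$, and a smooth function $\psi>0$ equal to $r^{-2-q_1}$ near infinity.

The weighted Sobolev spaces $W^{m,p}_{-q}$ are those of \cite{Bartnik86}. We write $C^\infty_{-q_1}$ for the Fr\'echet space of smooth tensors with $\partial^\alpha T=O(r^{-q_1-|\alpha|})$ for all $\alpha$. Since $q$ and $q_1$ lie in $(0,1)$, the Laplacian plus suitably decaying lower order terms is Fredholm of index zero in the Sobolev and H\"older spaces with these weights.

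\begin{defn}\label{defX}
Let $\cX$ be the set of smooth pairs $(g,k)$ with
\[
(g-\delta,k)\in W^{2,p}_{-q}\times W^{1,p}_{-1-q},
\]
with the topology of this Banach space. Let $\Phi(g,k)=(\mu,J)\in L^p_{-2-q}$ and $\cV(M)=\Phi^{-1}(0)$. A path in $\cX$ is \emph{strict} if it is also continuous in $C^\infty_{loc}$ and satisfies $\mu>|J|$ everywhere.
\end{defn}

\begin{defn}\label{defnorm}
The pair $(g,k)$ is \emph{normalized} if $k$ has compact support, $g-\delta\in C^\infty_{-q_1}$, $g$ is conformal to $\delta$ near infinity, and $\mu-|J|$ is bounded below by a positive multiple of $\psi$.
\end{defn}

For a vector field $Y$ let $\cD Y=\mathcal L_Yg-\frac12(\Div_gY)g$, and for a function $\varphi$ let
\begin{equation}\label{defT}
\cT(g,k;\varphi,Y)=\Phi(g,k+\cD Y)+\left(-2\Delta_g\varphi-|\nabla\varphi|_g^2,\ 2(k+\cD Y)(\nabla\varphi,\cdot)\right).
\end{equation}
If $\cT=(\mu',J')$, then the data $(e^{2\varphi}g,e^{\varphi}(k+\cD Y))$ have densities $(e^{-2\varphi}\mu',e^{-\varphi}J')$. This remains true if $\cD$ is formed with another metric. The principal part of $\cT$ in $(\varphi,Y)$ is $(-2\Delta\varphi,\Delta Y)$, so its linearization $W^{2,p}_{-q}\to L^p_{-2-q}$ is Fredholm. We need the following result of Corvino-Schoen \cite[Proposition 3.1]{CS}; see also \cite{Bartnik05,EHLS} for Sobolev asymptotics.

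\begin{thm}\label{thmCS}
At each point of $\cV(M)$, the map $D\Phi:W^{2,p}_{-q}\times W^{1,p}_{-1-q}\to L^p_{-2-q}$ is surjective.
\end{thm}

As in \cite{CS}, it follows by density that for $(g,k)\in\cV(M)$ there is a finite-dimensional space $B$ of smooth compactly supported pairs $(\dot g,\dot k)$ such that
\begin{equation}\label{corr}
W^{2,p}_{-q}\times B\ni(\varphi,Y,\dot g,\dot k)\longmapsto\cT(g+\dot g,k+\dot k;\varphi,Y)
\end{equation}
has surjective derivative at $0$, with finite-dimensional kernel.

We now come to the version of Jang's equation that we use.

\begin{defn}\label{defJang}
A \emph{profile} is a smooth nonincreasing function $\Theta:\R\to\R$ which vanishes near $0$. A \emph{Jang graph} of $(g,k)$ with profile $\Theta$ is a metric $\bar g=g+df^2$, where $f\in C^\infty_{-q_1}$ solves
\begin{equation}\label{Jang}
\bar g^{ij}\left(k_{ij}-\frac{\nabla^g_{ij}f}{W}\right)=\frac{\Theta(f)}{2W},\qquad W=\sqrt{1+|df|_g^2}.
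\end{equation}
The profile is \emph{slowly varying} if $2C_0|\Theta'(f)|\leq\mu-|J|$ on $M$, where $C_0$ is the universal constant of Lemma \ref{lemalg}.
\end{defn}

Equation \eqref{Jang} differs from the capillary regularization of \cite{SY} by the factor $1/W$ on the right. This factor makes the quantity in \eqref{trace} below a function of $f$ alone.

We will use the following regularity result of Eichmair \cite[Appendix A]{Eichmair}. Graphs in $(M\times\R,g+dt^2)$ with mean curvature bounded by $C$ are almost minimizing boundaries. Hence, near each of its points, such a graph is a $C^{1,\alpha}$ graph over its tangent plane, with radius and norm depending only on $g$ and $C$.

Lastly, umbilic data $(g,\lambda g)$ satisfy $\mu>|J|$ exactly when
\begin{equation}\label{umb}
R_g+6\lambda^2>4|d\lambda|_g,
\end{equation}
an inequality familiar from Gromov's $\mu$-bubbles \cite{Gromov}. A \emph{round neck} in such data is an embedded sphere near which $\lambda=0$ and $g$ is the product of a round metric with an interval.

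\section{Proof of Main Results}

We begin with a four-component form of the Schoen-Yau identity. Let $\bar g$ be any metric, with scalar curvature $\bar R$ and Einstein tensor $\bar G$. Unlabelled operations refer to $\bar g$. Given functions $u>0$ and $F$, put
\[
v=-\nabla\log u,\qquad a=u^{-1}\nabla F,\qquad W=(1-|a|^2)^{-1/2},
\]
and assume $|a|<1$. The graph $t=F$ in $\mathbf g=-u^{-1}dt^2+u\bar g$ is then spacelike, with induced metric $g=u(\bar g-a\otimes a)$. Let $n$ be its future unit normal and $h=\mathbf g(\nabla^{\mathbf g}_\cdot n,\cdot)$. Given a symmetric tensor $\Pi^{ij}$, define $k=h+\kappa$ by
\begin{equation}\label{defPi}
\pi^{ij}\,dV_g=\Pi^{ij}\,dV_{\bar g},\qquad\text{where}\quad\pi^{ij}=(\Tr_g\kappa)g^{ij}-g^{il}g^{jm}\kappa_{lm}.
\end{equation}
This is a bijection between tensors $\Pi$ and tensors $k$.

Write $a=|a|\nu$ with $|\nu|=1$. Let $b=\Pi(\nu,\nu)$, let $\beta$ be the part of $\Pi\nu$ orthogonal to $\nu$, and let $c$ and $\hat\Pi$ be the trace and the trace-free part of $\Pi$ on $\nu^\perp$. Set
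\begin{equation}\label{defZ}
Z(a,\Pi)=\frac12bc-\frac14(1-|a|^2)b^2-|\beta|^2-\frac{|\hat\Pi|^2}{2(1-|a|^2)} .
\end{equation}
At $a=0$ this equals $\frac14(\Tr\Pi)^2-\frac12|\Pi|^2$ for every choice of $\nu$.

\begin{lem}\label{lemid}
Define
\begin{align*}
\cE&=\tfrac12\bar R+\Div(v+\Pi a)+Z-\tfrac14|v|^2,\\
\cP&=\Div\Pi-\Pi v-\bar Ga+\left(Z-\tfrac14|v|^2\right)a+\tfrac12\big(a\cdot v+\Tr\Pi+\Pi(a,a)\big)v .
\end{align*}
Then $(g,k)$ satisfies $\mu>|J|_g$ if and only if $\cE>|\cP|$. Moreover, $\cE\geq u(\mu-|J|_g)$.
\end{lem}

\begin{proof}
Let $e_0=u^{1/2}\partial_t$ and $e_i=u^{-1/2}\bar e_i$, where the $\bar e_i$ are $\bar g$-orthonormal. Then $n=W(e_0+a^ie_i)$ and $dV_g=u^{3/2}W^{-1}dV_{\bar g}$. Regarding $J$ as a vector tangent to the graph, we claim that
\begin{equation}\label{vector}
\mu n-J=u^{-1}W\left(\cE e_0+\cP^ie_i\right).
\end{equation}
The first assertion follows at once. The second follows by pairing with $e_0$, whose tangential part has length less than $W$.

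Let $\mathbf G$ be the Einstein tensor of $\mathbf g$. Inserting $k=h+\kappa$ in \eqref{constraints} and using the Gauss and Codazzi equations for $h$ gives
\begin{equation}\label{three}
\mu n-J=-\mathbf G(n,\cdot)^\sharp+\left(\pi^{ij}h_{ij}\,n+\Div_g\pi\right)+\left(\tfrac14(\Tr_g\pi)^2-\tfrac12|\pi|_g^2\right)n .
\end{equation}
For the first term, the formulas for a static metric and a conformal change give $\mathbf G(e_0,e_i)=0$ and
\[
u\mathbf G(e_0,e_0)=\tfrac12\bar R+\Div v-\tfrac14|v|^2,\qquad
u\mathbf G(e_i,e_j)=\bar G_{ij}-\tfrac12v_iv_j+\tfrac14|v|^2\delta_{ij}.
\]
The second term is the covariant divergence of $\pi^{ij}\partial_j\iota$, where $\iota(x)=(F(x),x)$. The nonzero Christoffel symbols of $\mathbf g$ are
\[
\Gamma^t_{ti}=\tfrac12v_i,\qquad\Gamma^i_{tt}=\tfrac12u^{-2}v^i,\qquad
\Gamma^i_{jl}=\bar\Gamma^i_{jl}-\tfrac12\left(\delta^i_jv_l+\delta^i_lv_j-\bar g_{jl}v^i\right).
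\]
Hence this term is $u^{-3/2}W$ times the vector whose $\partial_t$ component and spatial part are
\[
\Div(\Pi\nabla F)+\Pi(\nabla F,v)=u\Div(\Pi a),\qquad
\Div\Pi-\Pi v+\tfrac12\big(\Tr\Pi+\Pi(a,a)\big)v .
\]
For the third term, we have $\Tr_g\pi=u^{-1/2}W(c+W^{-2}b)$ and
\[
|\pi|_g^2=u^{-1}W^2\left(\tfrac12c^2+|\hat\Pi|^2+2W^{-2}|\beta|^2+W^{-4}b^2\right),
\]
so that it equals $u^{-1}Zn$. Adding the three terms gives \eqref{vector}.
\end{proof}

The next lemma is the pointwise inequality behind the deformation.

\begin{lem}\label{lemalg}
There are constants $1\leq j_0\leq C_0$ and a smooth function $j$ on $[0,\infty)$, with $j=j_0$ near $0$ and $0\leq j(\sigma)\leq C_0(1-\sigma)$ on $[0,1]$, such that the following holds. Let $\sigma\in[0,1]$, let $a_0$ and $v$ be vectors with $|a_0|<1$, and let $\Pi_0$ be a symmetric tensor. Put
\begin{gather*}
\Theta=\Tr\Pi_0+\Pi_0(a_0,a_0),\qquad\vartheta=j(\sigma)\Theta,\qquad a=\sigma a_0,\qquad X=\Pi_0a_0,\\
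\xi=(1-\sigma^2)X-\vartheta a,\qquad z=v-\xi,\qquad\varrho=\sigma j'+\tfrac12(\sigma+j),\\
D=Z(a,\sigma\Pi_0+\vartheta\bar g^{-1})-Z(a_0,\Pi_0).
\end{gather*}
Then
\begin{equation}\label{alg}
D-\tfrac14|v|^2+v\cdot z\ \geq\ \left|\left(D-\tfrac14|v|^2\right)a+\tfrac12(a\cdot z)v+\varrho\,\Theta v\right| .
\end{equation}
\end{lem}

\begin{proof}
Let $\sigma_0>0$ be small. For $\sigma\geq\sigma_0$ put $j=\frac13(\sigma^{-1/2}-\sigma)$, so that $\varrho=0$ there. Extend $j$ to $[0,\sigma_0]$ by cutting off its derivative on $[\sigma_0/2,\sigma_0]$. On $[0,\sigma_0]$ we then have $j\geq j(\sigma_0)$ and $0\leq-\sigma j'\leq j$, and hence $|\varrho|\leq\frac12(\sigma+j)$.

Let $A=|a_0|$ and $\epsilon=1-\sigma^2$, and let $b,c,\beta,\hat\Pi$ be the components of $\Pi_0$. Then
\[
c=\Theta-(1+A^2)b,\qquad X=A(b\nu+\beta),\qquad\xi=A\big((\epsilon b-\sigma\vartheta)\nu+\epsilon\beta\big).
\]
Put $T=\Theta/3$. Expanding \eqref{defZ} and dropping the nonnegative contribution of $\hat\Pi$, we find
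\begin{equation}\label{Dlow}
\begin{split}
D&\geq D_1+\tfrac14A^2(\epsilon b-\sigma\vartheta)^2+\epsilon|\beta|^2,\\
D_1&=\tfrac34\left(\epsilon(b-T)^2+(\vartheta+\sigma T)^2-T^2\right).
\end{split}
\end{equation}
Let $y$ be a unit vector and $\tau=a\cdot y$, so that $|\tau|\leq\sigma$. We must show that
\[
I=(1-\tau)\left(D-\tfrac14|v|^2\right)+v\cdot z-\tfrac12(a\cdot z)(v\cdot y)-\varrho\,\Theta\,v\cdot y
\]
is nonnegative.

Suppose first that $\sigma\geq\sigma_0$. Then $\vartheta+\sigma T=\sigma^{-1/2}T$, and so
\[
D_1=\tfrac34\left(\epsilon(b-T)^2+\tfrac{1-\sigma}{\sigma}T^2\right),\qquad
\epsilon b-\sigma\vartheta=\epsilon(b-T)+(1-\sqrt\sigma)T .
\]
The Cauchy-Schwarz inequality gives
\[
(\epsilon b-\sigma\vartheta)^2\leq\frac43(1-\sigma)\left(1+\sigma+\frac{\sigma}{(1+\sqrt\sigma)^2}\right)D_1\leq3(1-\sigma)D_1 .
\]
Also $(1-\sigma)(\epsilon-\frac14\epsilon^2)\geq\frac14\epsilon^2$. Therefore \eqref{Dlow} implies
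\begin{equation}\label{Dxi}
D\geq\tfrac14|\xi|^2,\qquad(1-\sigma)\left(D-\tfrac14|\xi|^2\right)\geq\tfrac14|\xi|^2 .
\end{equation}
Now write $v=m+\frac12\xi$ and $z=m-\frac12\xi$. Then $v\cdot z=|m|^2-\frac14|\xi|^2$ and $|v|^2\leq2|m|^2+\frac12|\xi|^2$. The eigenvalues of the symmetric part of $a\otimes y$ lie in $[\frac{\tau-1}2,\frac{\tau+1}2]$, and $|a\wedge y|^2\leq1-\tau^2$. Thus
\begin{align*}
(a\cdot z)(v\cdot y)&=(a\cdot m)(m\cdot y)-\tfrac14(a\cdot\xi)(\xi\cdot y)+\tfrac12\langle a\wedge y,m\wedge\xi\rangle\\
&\leq\tfrac{1+\tau}2|m|^2+\tfrac{1-\tau}8|\xi|^2+\tfrac12\sqrt{1-\tau^2}\,|m||\xi|\\
&\leq(1+\tau)|m|^2+\tfrac{1-\tau}4|\xi|^2 .
\end{align*}
When these bounds are inserted in $I$, the terms in $|m|^2$ cancel. What remains is $I\geq(1-\tau)(D-\frac14|\xi|^2)-\frac14|\xi|^2$, which is nonnegative by \eqref{Dxi}.

Suppose next that $\sigma\leq\sigma_0$. Then $|\Theta|\leq C\sqrt{\sigma_0}\,|\vartheta|$ and $|\varrho\Theta|\leq\frac12|\vartheta|+\frac12\sigma|\Theta|$. Put
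\begin{equation}\label{defS}
S=\tfrac14(3+A^2)b^2+|\beta|^2\geq|X|^2 .
\end{equation}
By \eqref{Dlow}, up to an error of at most $C\sqrt{\sigma_0}\,(S+\vartheta^2+|v|^2)$ with $C$ universal, $I$ is bounded below by
\[
S+\tfrac34\vartheta^2+\tfrac34|v|^2-|v||X|-\tfrac12|\vartheta||v|\ \geq\ \tfrac12S+\tfrac14\vartheta^2+\tfrac18|v|^2 .
\]
So $I\geq0$ once $\sigma_0$ is fixed small enough.
\end{proof}

Now let $\bar g$ be a Jang graph of normalized data $(g,k)$. We represent $(g,k)$ as in Lemma \ref{lemid} with $u=1$ and $F=f$, and denote the corresponding quantities by $a_0=\nabla f$, $\Pi_0$, $Z_0$, $\cE_0$ and $\cP_0$. Here $W$ is the function in \eqref{Jang} and $h=W^{-1}\nabla_g^2f$. From \eqref{defPi}, the trace of $\kappa$ on $\nu^\perp$ is $b/W$ and $\kappa(\nu,\nu)=(c-W^{-2}b)/(2W)$. Hence \eqref{Jang} says precisely that
\begin{equation}\label{trace}
\Tr\Pi_0+\Pi_0(a_0,a_0)=\Theta(f).
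\end{equation}
We put $X=\Pi_0a_0$, which is $O(r^{-3-2q_1})$. When $\Theta=0$, this is the vector field $X$ of \cite{SY,ALY}, we have $-Z_0=\frac12|h-k|^2+|X|^2$, and the formula for $\cE_0$ is the Schoen-Yau identity.

The conformal factors along the path are provided by the following lemma.

\begin{lem}\label{lemu}
There is a continuous path $u_s\in1+C^\infty_{-q_1}$, $0\leq s\leq1$, with $u_1=1$ and $u_s>s$ for $s<1$, of solutions of
\begin{equation}\label{equ}
\Div\left(\nabla u+\left(u-\frac{s^2}{u}\right)X-s\,j\!\left(\frac su\right)\Theta(f)\nabla f\right)=0 .
\end{equation}
\end{lem}

\begin{proof}
For a vector field $V\in C^\infty_{-2}$ consider $L_Vw=\Div(\nabla w+wV)$. Its adjoint $\Delta-V\cdot\nabla$ has no decaying kernel, by the maximum principle. So $L_V$ is an isomorphism from $C^{2,\alpha}_{-q_1}$ to $C^{0,\alpha}_{-2-q_1}$. Moreover, a solution of $L_Vw=0$ with a positive limit at infinity is positive. Indeed, deform $V$ linearly from $0$, where the solution is constant. By the strong maximum principle its minimum can never reach zero.

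We use the continuity method, starting from $u=1$ at $s=1$. The linearization of \eqref{equ} at a positive solution has the form $L_V$, so the solution continues uniquely to nearby $s$. With $\sigma=s/u$, the function $w=u-s$ satisfies
\[
L_Vw=0,\qquad V=(1+\sigma)X-\frac{\sigma j(\sigma)}{1-\sigma}\Theta(f)\nabla f,
\]
and tends to $1-s$. The field $V$ is smooth because $j(1)=0$. Thus for $s<1$ we have $w>0$ and $0\leq\sigma<1$, and consequently $|V|\leq2|X|+C_0|\Theta(f)|$.

Multiply the equation by $w^{-1}-(1-s)^{-1}$ and integrate. The boundary term vanishes since $q_1>\frac12$, and we get $\|\nabla\log w\|_{L^2}\leq\|V\|_{L^2}\leq C$. By the Sobolev inequality $\log(w/(1-s))$ is bounded in $L^6$. By the Harnack inequality on unit balls \cite[Theorem 8.20]{GT} it is bounded pointwise. So $u$ is bounded above and away from zero, uniformly in $s$.

Interior estimates now bound all derivatives of $u$. Since $X$ decays fast and $\Theta(f)$ has compact support, weighted estimates for $\Delta$ bound $u-1$ in $C^\infty_{-q_2}$ for every $q_2<1$. The solutions therefore stay in a compact subset of $1+C^\infty_{-q_1}$, and the path extends to $s=0$.
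\end{proof}

\begin{proof}[Proof of Theorem \ref{thmJang}]
Let $(g_s,k_s)$ be the data of Lemma \ref{lemid} defined by
\[
u=u_s,\qquad F=sf,\qquad\Pi=\sigma\Pi_0+\vartheta\bar g^{-1},\qquad\text{where }\sigma=s/u_s,\quad\vartheta=j(\sigma)\Theta(f).
\]
Then $a=\sigma a_0$ has length less than $1$. The path is continuous in $\cX$ and in $C^\infty_{loc}$, and (ii) and (iii) follow from \eqref{defPi}.

By \eqref{trace} we may use the notation of Lemma \ref{lemalg}. Since $\nabla\sigma=\sigma v$, we have
\begin{align*}
v+\Pi a&=X+z,\\
\Div\Pi-\Pi v-\bar Ga&=\sigma(\Div\Pi_0-\bar Ga_0)+(\sigma j'-j)\Theta v+j\Theta'(f)a_0,\\
a\cdot v+\Tr\Pi+\Pi(a,a)&=a\cdot z+\sigma\Theta+3\vartheta .
\end{align*}
Also $\Div\Pi_0-\bar Ga_0=\cP_0-Z_0a_0$. Therefore
\begin{align*}
\cE&=\cE_0+D-\tfrac14|v|^2+\Div z,\\
\cP&=\sigma\cP_0+\left(D-\tfrac14|v|^2\right)a+\tfrac12(a\cdot z)v+\varrho\,\Theta v+j\Theta'(f)a_0 .
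\end{align*}
Equation \eqref{equ} reads $\Div(uz)=0$, that is, $\Div z=v\cdot z$. Hence \eqref{alg} gives
\[
\cE-|\cP|\ \geq\ \sigma\left(\cE_0-|\cP_0|\right)+(1-\sigma)\left(\cE_0-C_0|\Theta'(f)|\right).
\]
Both brackets are positive, by Lemma \ref{lemid} and because the profile is slowly varying. This proves (i).
\end{proof}

Next we construct Jang graphs, and we arrange that the regions where $\Theta(f)$ has opposite signs are separated by long cylinders.

\begin{prop}\label{propexist}
Let $(g,k)$ be normalized. There are a compact set $K=M\setminus\{r>r_0\}$ and a constant $C$ with the following property. For all $\ell,\eta>0$ there are a Jang graph with slowly varying profile and a number $t_0$ such that:
\begin{itemize}
\item[(i)] $\Theta=0$ on $[t_0-2\ell,t_0+2\ell]$, and $U=\{|f-t_0|\leq2\ell\}$ lies in $K$,
\item[(ii)] $U\cong\Sigma\times[-2\ell,2\ell]$ with $t=f-t_0$, where $\Sigma$ is a closed oriented surface, possibly empty or disconnected,
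\item[(iii)] on $U$, the metric $\bar g$ is $\eta$-close in $C^2$ to a product $\gamma+dt^2$ with curvature bounded by $C$.
\end{itemize}
\end{prop}

\begin{proof}
As in \cite{SY}, for large $r_0$ the graph of
\[
f_+(r)=\int_r^\infty\left((\rho/r_0)^{2+2q_1}-1\right)^{-1/2}d\rho,\qquad r\geq r_0,
\]
has negative mean curvature for $r>r_0$ and is vertical at $r_0$. Also $f_+=O(r^{-q_1})$. We take $r_0$ so large that $k$ is supported in $K$, and we put $\mu_0=\min_K(\mu-|J|)$. For $N>f_+(r_0)$ let $\Theta$ be a profile which vanishes on $[-N,N]$, satisfies $2C_0|\Theta'|\leq\mu_0$, and tends to $\mp\infty$ at $\pm\infty$.

We first solve \eqref{Jang} on $M\setminus\{r>\rho\}$ with $f=0$ on the boundary. At an interior maximum $\Theta(f)\geq2\Tr_gk$, and at an interior minimum $\Theta(f)\leq2\Tr_gk$. Thus
\begin{equation}\label{Thetabound}
|\Theta(f)|\leq2\sup|\Tr_gk|,
\end{equation}
and $f$ is bounded. Sliding the graphs of $\pm f_+$ vertically, and using $t\Theta(t)\leq0$, gives $|f|\leq f_+-f_+(\rho)$ for $r\geq r_0$. In particular the gradient is bounded on the boundary.

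For the interior gradient bound we argue as in \cite{Korevaar}. Let $\mathbf n$ be the upward unit normal of the graph in $(M\times\R,g+dt^2)$, and let $\phi=\mathbf n^t=1/W$. The second fundamental form of this graph is $h$, and by \eqref{Jang} its mean curvature is
\[
H=\Tr_gk-k(\mathbf n,\mathbf n)-\tfrac12\Theta(f)\phi .
\]
The horizontal part of $\nabla f$ has length at most $\phi$, and the derivative of $\mathbf n$ along $\nabla f$ has length $|\nabla\phi|$. The Jacobi equation therefore gives
\[
\Delta\phi=-\left(|h|^2+\operatorname{Ric}(\mathbf n,\mathbf n)\right)\phi-\nabla H\cdot\nabla f\leq C\phi+C|\nabla\phi| .
\]
Moreover $|\nabla f|^2=1-\phi^2$ and $|\Delta f|=|H|\phi\leq C$. At an interior minimum of $\log\phi+\Lambda f$ we get $0\leq C+C\Lambda-\Lambda^2(1-\phi^2)$. For large $\Lambda$ this forces $\phi\geq\frac12$ there, so $W$ is bounded everywhere.

These estimates persist when $k$ is multiplied by a number in $[0,1]$, and they do not depend on $\rho$. The Leray-Schauder theorem \cite{GT} and the limit $\rho\to\infty$ give a solution on $M$. Outside $K$ we have $|f|\leq f_+<N$, so $f$ solves the minimal surface equation there, and rescaled interior estimates give $f\in C^\infty_{-q_1}$. The function $\Theta'(f)$ vanishes outside $K$, so the profile is slowly varying.

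Now let $N\to\infty$. By \eqref{Thetabound}, $H$ is bounded independently of $N$. The regularity result of Section 2 and Schauder estimates then bound $h$ and all its derivatives on $\{|f|\leq N-1\}$. They also bound the volume of small intrinsic balls from below.

By the pigeonhole principle there is $t_0\in[N/3,2N/3]$ such that $U'=\{|f-t_0|\leq2\ell+2\}\subset K$ has $g$-volume $O(1/N)$. This volume is $\int_{U'}\phi\,dV_{\bar g}$. By interpolation, $\phi$ and all its derivatives tend to zero uniformly on $U$. Since $|\nabla f|^2=1-\phi^2$ and $\nabla^2f=\phi h$, the flow of $\nabla f/|\nabla f|^2$ from $\Sigma=\{f=t_0\}$ gives (ii) and (iii) for large $N$.
\end{proof}

We now make these cylinders round and add one more neck near infinity. Fix a smooth function $\Psi>0$ on $(0,\infty)$ with $\Psi''<0$, such that $\Psi(y)=\sqrt y$ for $y\geq\frac12$ and $\Psi(y)=c_0+c_1y^{q_1}$ near $0$, where $c_0,c_1>0$. For $r_1>0$, the metric
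\[
g^{r_1}=\left(c_0^{-1}\Psi(r_1/r)\right)^4\delta
\]
is asymptotically flat, has positive scalar curvature, and is a round cylinder for $r\leq2r_1$.

\begin{prop}\label{propneck}
Let $(g,k)$ be normalized. For every sufficiently large $r_1$, it is joined by a strict path to umbilic data $(g',\lambda g')$ such that:
\begin{itemize}
\item[(i)] $g'=g^{r_1}$ and $\lambda=0$ for $r\geq r_1/2$,
\item[(ii)] there are finitely many disjoint round necks, one of them $\{r=r_1\}$, such that $\lambda$ does not change sign on any component of their complement.
\end{itemize}
\end{prop}

\begin{proof}
Take the Jang graph of Proposition \ref{propexist}, with $\ell$ large and then $\eta$ small, both in terms of $\mu_0$ and $C$. Put $\vartheta=j_0\Theta(f)$.

\emph{Step 1: a linear criterion.} Let $\hat g$ be a metric equal to $\bar g$ outside $U$, and let $\rho\in1+C^\infty_{-q_1}$ be positive. By Lemma \ref{lemid} with $F=0$, the data $(\rho^4\hat g,\frac12\rho^2\vartheta\hat g)$ satisfy $\mu>|J|$ if and only if
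\begin{equation}\label{convex}
-8\Delta_{\hat g}\rho+\left(R_{\hat g}+\tfrac32\vartheta^2\right)\rho>2\,|\rho\,d\vartheta-2\vartheta\,d\rho|_{\hat g} .
\end{equation}
The set of such $\rho$ is convex. For $\hat g=\bar g$ it contains $u_0^{1/4}$, which corresponds to the endpoint of the path in Theorem \ref{thmJang}. Let
\[
L=-4\Delta_{\hat g}+R_{\hat g}+\vartheta^2-2j_0|\Theta'(f)| .
\]
If $w>0$ and $Lw>0$, then $\rho=\sqrt w$ satisfies \eqref{convex}. This follows from $-8\Delta\rho/\rho=-4\Delta w/w+2|d\log w|^2$ and $2|\vartheta||d\log w|\leq\frac12\vartheta^2+2|d\log w|^2$.

Suppose that for some $c_2>0$ and all compactly supported $\phi$,
\begin{equation}\label{coer}
\int_M\phi L\phi\geq c_2\left(\int_K\phi^2+\int_{M\setminus K}|\nabla\phi|^2\right).
\end{equation}
Then $L$ is an isomorphism in the weighted spaces. So for every smooth $\psi_1>0$ equal to $\psi$ near infinity, there is a unique $w\in1+C^\infty_{-q_1}$ with $Lw=\psi_1$. Testing with the negative part of $w$ and using the strong maximum principle shows that $w>0$. Thus every path of metrics $\hat g$ which starts at $\bar g$ and satisfies \eqref{coer} continues our strict path.

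\emph{Step 2: the Jang metric satisfies \eqref{coer}.} With $S$ as in \eqref{defS}, Lemma \ref{lemid} and \eqref{trace} give
\[
\bar R\geq2(\mu-|J|)-2\Div X+2S-b\,\Theta(f).
\]
We have $4\phi X\cdot\nabla\phi\geq-3|\nabla\phi|^2-\frac43S\phi^2$ and $\frac23S-b\Theta\geq-\frac12\Theta^2\geq-\vartheta^2$. Since $2j_0|\Theta'(f)|\leq\mu-|J|$, integration by parts yields
\begin{equation}\label{coer2}
\int_M\phi L\phi\geq\int_M|\nabla\phi|^2+\mu_0\int_K\phi^2 .
\end{equation}

\emph{Step 3: long product cylinders.} By a linear interpolation supported in $U$, we make $\hat g=\gamma+dt^2$ for $|t|\leq\ell$. As $\eta$ is small, \eqref{coer2} persists with its right side halved. Testing it with $\cos(\pi t/2\ell)$ times a function on $\Sigma$ shows that on each component of $\Sigma$,
\begin{equation}\label{eig}
\lambda_1(-4\Delta_\gamma+R_\gamma)\geq\tfrac12\mu_0-\pi^2\ell^{-2}\geq\tfrac14\mu_0 .
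\end{equation}
By the Gauss-Bonnet theorem each component is a sphere. Let $e>0$ be a first eigenfunction on each component.

Next we stretch the part $|t|\leq\ell/2$ to an arbitrary length $T$. Choose functions $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_i|\leq10/\ell$, such that $\chi_1=1$ on the stretched part and $\chi_1$ is supported in $\{|t|\leq\ell\}$. Then
\[
\int\phi L\phi=\sum_i\int\chi_i\phi\,L(\chi_i\phi)-4\sum_i\int|\nabla\chi_i|^2\phi^2 .
\]
We apply \eqref{eig} to $\chi_1\phi$ and the halved form of \eqref{coer2} to $\chi_2\phi$. Since $\ell$ is large, this proves \eqref{coer} with $c_2$ independent of $T$.

Fix a function $w_1$ equal to $e$ for $|t|\leq\ell$ and to $1$ near infinity. Choose $\psi_1$ equal to $Lw_1=\lambda_1e$ on the stretched part and independent of $T$ elsewhere. Then $L(w-w_1)$ vanishes on the stretched part, and elsewhere it is a fixed smooth function in $L^{6/5}$. By \eqref{coer} and the Sobolev inequality, $\int_K(w-w_1)^2$ is bounded independently of $T$.

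For large $T$ there is consequently a segment of the cylinder, of length $10$, on which $w-w_1$ is as small as we wish in $L^2$. By interior estimates it is small in $C^2$ on the middle half of this segment. Cutting off $w-w_1$ there, we obtain a positive function $w$ with $Lw>0$ which equals $e$ on a shorter segment.

\emph{Step 4: round necks.} As in \cite{MS}, let $\gamma_\zeta=\exp(2\zeta\upsilon)\gamma$, $0\leq\zeta\leq1$, be a conformal path ending at a round metric on each component. The form $\int(4|\nabla\phi|^2+R_{\gamma_\zeta}\phi^2)\,dA_{\gamma_\zeta}$ is affine in $\zeta$ and positive at both ends. So the first eigenvalue is positive for every $\zeta$. Let $e_\zeta>0$ be a smooth family of first eigenfunctions with $e_0=e$.

Stretch further the segment on which $w=e$. On it choose a slowly varying function $\zeta(t)$ equal to $0$ near the ends and to $1$ near the middle. The pairs
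\[
\hat g=\gamma_{s\zeta(t)}+dt^2,\qquad w=e_{s\zeta(t)},\qquad0\leq s\leq1,
\]
satisfy $Lw>0$. At $s=1$ the middle cross-section is a union of round necks, because $e_1$ is locally constant. This cross-section is a level set of $f$. We have $\vartheta\leq0$ above it and $\vartheta\geq0$ below it.

\emph{Step 5: the end.} Near infinity we now have $\lambda=0$, and the metric $w^2(g+df^2)$ has scalar curvature at least a positive multiple of $\psi$. Cutting off $df^2$ far out changes the scalar curvature by $O(r^{-4-2q_1})$. So after another strict path the metric is $\rho^4\delta$ on some region $r\geq r_2$, with $\Delta_\delta\rho<0$ and $\rho\to1$.

The function $\rho_*=\frac14\Psi(r_1/r)$ is strictly superharmonic too. For large $r_1$ we have $\rho_*>\rho+\frac12$ near $r=r_2$, and $\rho_*<\rho-\frac12$ for $r\geq r_1/2$. A regularized minimum $\tilde\rho$ of $\rho$ and $\rho_*$ is therefore strictly superharmonic, equals $\rho$ near $r=r_2$, and equals $\rho_*$ for $r\geq r_1/2$. We interpolate linearly from $\rho$ to $4\tilde\rho/c_0$, rescaling the data inside $r=r_2$ by the corresponding constant. This is a strict path, and it achieves (i).
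\end{proof}

A region in which $\lambda$ has one sign can be deformed freely.

\begin{lem}\label{lemflex}
Let $(g,\lambda g)$ satisfy \eqref{umb}, and let $Q$ be a compact domain, bounded by round necks, on which $\lambda$ does not change sign. Let $g'$ be a metric of positive scalar curvature on $Q$ which equals $g$ near $\partial Q$. Then there is a strict path, constant outside $Q$, from $(g,\lambda g)$ to data equal to $(g',0)$ on $Q$.
\end{lem}

\begin{proof}
We may assume $\lambda\geq0$ on $Q$. Choose a constant $\Lambda>0$ such that
\[
R_{(1-s)g+sg'}+6\Lambda^2>4|d\lambda|_g\quad\text{on }Q,\qquad0\leq s\leq1 .
\]
Stretch product collars of $\partial Q$ in $Q$ on which $g=g'$ and $\lambda=0$. Once they are long, there is a function $\lambda_*\geq0$ which vanishes near $\partial Q$, equals $\Lambda$ on the rest of $Q$ beyond the collars, and satisfies $4|d\lambda_*|<R_g$ on the collars.

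Now deform linearly, in turn, $\lambda$ to $\lambda+\lambda_*$, then $\lambda+\lambda_*$ to $\lambda_*$, then $g$ to $g'$, and then $\lambda_*$ to $0$. On the collars \eqref{umb} holds throughout. Elsewhere it holds in the first stage because $\lambda\geq0$, in the next two by the choice of $\Lambda$, and in the last because $R_{g'}>0$. Finally we shorten the collars again.
\end{proof}

It remains to pass between vacuum data and data with matter.

\begin{lem}\label{lemstart}
Every $(g,k)\in\cV(M)$ is the initial point of a path in $\cX$ which is strict away from that point, has $J=0$ near it, and ends at normalized data.
\end{lem}

\begin{proof}
Let $(g^t,k^t)$ be obtained by cutting off $(g-\delta,k)$ on $1/t\leq r\leq2/t$. It tends to $(g,k)$ in $\cX$ as $t\to0$. By \eqref{corr} and the implicit function theorem, for small $t\geq0$ there is a continuous family of solutions of
\[
\cT(g^t+\dot g,k^t+\dot k;\varphi,Y)=(t\psi,0)
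\]
starting at $0$. By elliptic regularity the corresponding data are smooth and vary continuously in $C^\infty_{loc}$. They have $\mu=te^{-2\varphi}\psi$ and $J=0$.

Fix a small $t>0$. Near infinity the metric is $e^{2\varphi}\delta$. There, $2\Delta_\delta\varphi+t\psi$ and $\Delta_\delta Y$ are quadratic in $(\partial\varphi,\partial Y)$, and hence are $O(r^{-2-2q})$. Since $2q>1$, weighted estimates give $\varphi\in C^\infty_{-q_1}$ and $Y\in C^\infty_{-1}$. So the new second fundamental form lies in $C^\infty_{-2}$. Cutting it off far out, along a linear path, changes $\mu$ and $J$ by $O(r^{-3})=o(\psi)$. The result is normalized.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propwaves}]
Write $\Phi_t=\Phi(g_t,k_t)$.

\emph{Step 1: the averaged problem.} Choose $B$ so that \eqref{corr} has surj\ective derivative at both endpoints. The derivative stays surjective for $t$ near $0$ and $1$. Let $\chi(t)$ have compact support in $(0,1)$ and equal $1$ for all other $t$. By compactness there is a finite-dimensional space $B'$ of smooth compactly supported pairs $V=(\dot\mu,\dot J)$ which spans the cokernel of the linearization in $(\varphi,Y)$ for every $t$.

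Write $\mathbf b=(\dot g,\dot k,V)\in B\times B'$ and $\mathbf z=(\varphi,Y,\mathbf b)$. Let $0\leq\zeta\leq1$ be smooth, compactly supported in $(0,1)\times M$, and equal to $1$ on the supports of all the $\chi V$. Put
\[
\mathcal S=\zeta^2(\Phi_t+\chi V),\qquad\cF(t,\mathbf z)=\cT(g_t+\dot g,k_t+\dot k;\varphi,Y)-\mathcal S .
\]
The derivative $D_{\mathbf z}\cF$ does not depend on $\zeta$. At $\mathbf z=0$ it is surjective with finite-dimensional kernel, so it has a right inverse which is continuous in $t$. Also $\cF(t,0)=(1-\zeta^2)\Phi_t$ tends to zero, uniformly in $t$, as $\zeta$ exhausts $(0,1)\times M$.

For a suitable $\zeta$, the implicit function theorem thus gives a continuous path $\mathbf z^0_t$ of arbitrarily small zeros of $\cF$, vanishing at $t=0,1$. It also gives continuous right inverses $\mathcal R_t$ of $D_{\mathbf z}\cF(t,\mathbf z_t^0)$. By elliptic regularity, $\mathbf z_t^0$ is continuous in $C^\infty_{loc}$ for $0<t<1$.

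Because $J=0$ for $t$ near the endpoints, $|J|/\mu$ stays away from $1$ on compact subsets of $M$, uniformly in $t\in(0,1)$. So for $\mathbf b$ in a ball independent of $\zeta$, the pair $\Phi_t+\chi V$ satisfies $\mu>|J|$ with respect to $g_t+\dot g$. We restrict $\mathbf b$ to this ball and arrange that $\mathbf z^0_t$ lies well inside it.

\emph{Step 2: waves.} Abbreviate $(g,k)=(g_t+\dot g,k_t+\dot k)$. Cover the spatial support of $\zeta$ by finitely many charts, with a partition of unity consisting of squares. In each chart choose finitely many linear functions $\theta_i$ such that $\Phi_t+\chi V$ always lies in the interior of the convex cone generated by the null pairs $(|d\theta_i|_g^2,|d\theta_i|_g\,d\theta_i)$. By convexity, positive coefficients may be chosen smoothly. This gives a finite decomposition
\[
\mathcal S=\sum_i\alpha_i^2\left(|d\theta_i|_g^2,\ |d\theta_i|_g\,d\theta_i\right),
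\]
where the $\alpha_i$ are compactly supported, smooth in $(x,\mathbf b)$ and continuous in $t$. After multiplying the $\theta_i$ by very different positive constants, we may assume that $d(\theta_i\pm\theta_l)\neq0$ on the common support of $\alpha_i$ and $\alpha_l$ whenever $i\neq l$.

In each chart choose smooth $g$-trace-free symmetric tensors $E_i$ with $E_i(\nabla\theta_i,\cdot)=0$ and $|E_i|_g^2=8$. For large $\omega$ put
\[
g^\omega=g+\frac1\omega\sum_i\alpha_iE_i\sin\omega\theta_i,\qquad
k^\omega=k+\frac12\sum_i\alpha_i|d\theta_i|_gE_i\cos\omega\theta_i .
\]
We call an expression \emph{oscillatory} if it is a finite sum of terms $Ae^{i\omega\theta}$, where $A$ is smooth, compactly supported and independent of $\omega$, and $d\theta\neq0$ on the support of $A$. We claim that, uniformly in $t$ and together with derivatives in $\mathbf b$,
\begin{equation}\label{osc}
\Phi(g^\omega,k^\omega)=\Phi(g,k)-\mathcal S+\text{oscillatory}+O(\omega^{-1}).
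\end{equation}

The terms of order $\omega$ vanish because each $E_i$ is transverse and trace-free. Among the terms of order one, those linear in a wave and those mixing two waves are oscillatory. The self-interaction of a wave may be computed with frozen coefficients, for a metric $dy^2+\gamma(y)$ and a tangential tensor $k(y)$. If $\mathcal A=\frac12\gamma'$ and $H=\Tr\mathcal A$, then
\[
R=-2H'-H^2-|\mathcal A|^2,\qquad J=-\left(\langle k,\mathcal A\rangle+(\Tr k)'\right)dy .
\]
Here $H$ and $\Tr k$ are $O(\omega^{-1})$, and their derivatives have mean zero. To leading order $\mathcal A=k=\frac12\alpha|d\theta|E\cos\omega\theta$, whose squared norm has mean $\alpha^2|d\theta|^2$. This proves \eqref{osc}.

\emph{Step 3: the exact solution.} Let $\cF_\omega(t,\mathbf z)=\cT(g^\omega,k^\omega;\varphi,Y)$, where $\cD$ is still formed with $g$. A zero of $\cF_\omega$ defines smooth vacuum data. By \eqref{defT} and \eqref{osc}, $\cF_\omega-\cF$ is a differential expression in $(\varphi,Y)$ with compactly supported coefficients. The coefficients of second derivatives are $O(\omega^{-1})$, and all others are oscillatory up to $O(\omega^{-1})$. In particular, $D^2_{\mathbf z}\cF_\omega$ is bounded on bounded sets, uniformly in $\omega$ and $t$.

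Thus $\cF_\omega(t,\mathbf z_t^0)$ is oscillatory up to $O(\omega^{-1})$. For each of its terms $(A_1,A_2)e^{i\omega\theta}$, add $\omega^{-2}|d\theta|^{-2}(-\frac12A_1,A_2)e^{i\omega\theta}$ to $(\varphi,Y)$. This produces a path $\mathbf z_t^1$, bounded uniformly in $\omega$, such that
\[
\cF_\omega(t,\mathbf z^1_t)=O(\omega^{-1}),\qquad
D_{\mathbf z}\cF_\omega(t,\mathbf z^1_t)\,\mathcal R_t=\mathrm{Id}+\mathcal K_\omega+O(\omega^{-1}).
\]
Here $\mathcal K_\omega=\sum e^{i\omega\theta}\mathcal K_\theta$ is a finite sum. The operators $\mathcal K_\theta$ on $L^p_{-2-q}$ are continuous in $t$ and independent of $\omega$. They are compact, since each is $\mathcal R_t$ followed by a first order operator with compactly supported coefficients, plus an operator of finite rank.

By the Riemann-Lebesgue lemma, $e^{i\omega\theta}\mathcal K_\theta y$ tends weakly to zero for each $y$. By compactness, $\mathcal K_{\theta'}e^{i\omega\theta}\mathcal K_\theta$ then tends to zero in norm. Hence $\|\mathcal K_\omega^2\|\to0$ uniformly in $t$, and $\mathrm{Id}+\mathcal K_\omega$ has a uniformly bounded inverse.

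For large fixed $\omega$, the inverse function theorem now gives a unique small $y_t$ with $\cF_\omega(t,\mathbf z_t^1+\mathcal R_ty_t)=0$, and $y_t$ is continuous in $t$. At $t=0,1$ there are no waves, $\mathbf z_t^1=0$ and $\cF_\omega(t,0)=0$, so $y_t=0$. We have obtained a path in $\cV(M)$ with the given endpoints.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take two elements of $\cV(M)$. Apply Lemma \ref{lemstart} and then Proposition \ref{propneck} to each of them, with the same $r_1$.

Consider one of the two resulting umbilic data sets, and let $Q$ be the closure of a bounded component of the complement of its necks. Capping off $\partial Q$ with balls gives a connected summand of $M\cup\{\infty\}$. By the uniqueness of prime decompositions \cite{Milnor}, this summand is again a connected sum of spherical space forms and copies of $S^2\times S^1$. For $M=\R^3$ it is $S^3$.

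By the construction of Gromov-Lawson \cite{GL}, $Q$ therefore carries a metric of positive scalar curvature which is a round cylinder near each boundary sphere. The radii can be prescribed, by changing them slowly along long collars. Every diffeomorphism of $S^2$ is isotopic to an isometry \cite{Smale}, so this metric can be made to agree with the given one near $\partial Q$. Applying Lemma \ref{lemflex} to each $Q$ in turn, we reach time-symmetric data of positive scalar curvature.

The two time-symmetric data sets obtained in this way both equal $(g^{r_1},0)$ on a neighborhood of $\{r\geq r_1\}$. One more application of Lemma \ref{lemflex}, with $Q=M\setminus\{r>r_1\}$ and $\lambda=0$, joins them by a strict path. The concatenation of all these paths satisfies the hypotheses of Proposition \ref{propwaves}. Hence the two given elements are joined by a path in $\cV(M)$.
\end{proof}

\begin{thebibliography}{99}
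\small

\bibitem{ALY} A. Alaee, M. Lesourd and S.-T. Yau, \emph{A localized spacetime Penrose inequality and horizon detection with quasi-local mass}, arXiv preprint, December 2019.

\bibitem{AG} B. Ammann and J. Gl\"ockle, \emph{Dominant energy condition and spinors on Lorentzian manifolds}, in Perspectives in Scalar Curvature, World Scientific, 2023.

\bibitem{BamlerKleiner} R. Bamler and B. Kleiner, \emph{Ricci flow and contractibility of spaces of metrics}, arXiv:1909.08710.

\bibitem{Bartnik84} R. Bartnik, \emph{Existence of maximal surfaces in asymptotically flat spacetimes}, Comm. Math. Phys. 94 (1984).

\bibitem{Bartnik86} R. Bartnik, \emph{The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. 39 (1986).

\bibitem{Bartnik05} R. Bartnik, \emph{Phase space for the Einstein equations}, Comm. Anal. Geom. 13 (2005).

\bibitem{BDKS} H. Bray, T. Dolmen, M. Khuri and D. Schmidt, \emph{Proof of the Penrose conjecture for maximally parameterized initial data sets}, arXiv:2610.20559.

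\bibitem{BrayKhuri} H. Bray and M. Khuri, \emph{P.D.E.'s which imply the Penrose conjecture}, Asian J. Math. 15 (2011).

\bibitem{Burnett} G. Burnett, \emph{The high-frequency limit in general relativity}, J. Math. Phys. 30 (1989).

\bibitem{ChenWu} B.-L. Chen and R.-B. Wu, \emph{On the existence of maximal foliations in general relativity}, arXiv:2608.26816.

\bibitem{CB} Y. Choquet-Bruhat, \emph{Construction de solutions radiatives approch\'ees des \'equations d'Einstein}, Comm. Math. Phys. 12 (1969).

\bibitem{CS} J. Corvino and R. Schoen, \emph{On the asymptotics for the vacuum Einstein constraint equations}, J. Differential Geom. 73 (2006).

\bibitem{Eichmair} M. Eichmair, \emph{The Plateau problem for marginally outer trapped surfaces}, J. Differential Geom. 83 (2009).

\bibitem{EHLS} M. Eichmair, L.-H. Huang, D. Lee and R. Schoen, \emph{The spacetime positive mass theorem in dimensions less than eight}, J. Eur. Math. Soc. 18 (2016).

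\bibitem{GG} R. Gicquaud and J. Gl\"ockle, \emph{On the topology of the space of vacuum initial data sets}, arXiv:2609.39987.

\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{Glockle} J. Gl\"ockle, \emph{On the space of initial values strictly satisfying the dominant energy condition}, Math. Ann. 388 (2024).

\bibitem{Glockle2} J. Gl\"ockle, \emph{An enlargeability obstruction for spacetimes with both big bang and big crunch}, arXiv:2111.02656.

\bibitem{Gromov} M. Gromov, \emph{Four lectures on scalar curvature}, in Perspectives in Scalar Curvature, World Scientific, 2023.

\bibitem{GL} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980).

\bibitem{HL} S. Hirsch and M. Lesourd, \emph{On the moduli space of asymptotically flat manifolds with boundary and the constraint equations}, arXiv:1911.02687.

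\bibitem{HuneauLuk} C. Huneau and J. Luk, \emph{High-frequency backreaction for the Einstein equations under polarized $U(1)$-symmetry}, Duke Math. J. 167 (2018).

\bibitem{Korevaar} N. Korevaar, \emph{An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation}, Proc. Sympos. Pure Math. 45, Part 2 (1986).

\bibitem{MS} C. Mantoulidis and R. Schoen, \emph{On the Bartnik mass of apparent horizons}, Classical Quantum Gravity 32 (2015).

\bibitem{Marques} F. C. Marques, \emph{Deforming three-manifolds with positive scalar curvature}, Ann. of Math. 176 (2012).

\bibitem{Milnor} J. Milnor, \emph{A unique decomposition theorem for 3-manifolds}, Amer. J. Math. 84 (1962).

\bibitem{OpenAI} OpenAI, \emph{Boundary graph deformations for the spacetime Penrose inequality}, preprint, 2026, github.com/openai/math.

\bibitem{SY} R. Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem II}, Comm. Math. Phys. 79 (1981).

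\bibitem{Smale} S. Smale, \emph{Diffeomorphisms of the 2-sphere}, Proc. Amer. Math. Soc. 10 (1959).

\bibitem{SW00} B. Smith and G. Weinstein, \emph{On the connectedness of the space of initial data for the Einstein equations}, Electron. Res. Announc. Amer. Math. Soc. 6 (2000).

\bibitem{SW04} B. Smith and G. Weinstein, \emph{Quasiconvex foliations and asymptotically flat metrics of non-negative scalar curvature}, Comm. Anal. Geom. 12 (2004).

\bibitem{Touati} A. Touati, \emph{High-frequency solutions to the constraint equations}, Comm. Math. Phys. 402 (2023).

\end{thebibliography}

\end{document}
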